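\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\bi}{\mathbf{i}}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}

\begin{document}
\title[Cluster monomials for quiver Hecke superalgebras]
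{Cluster monomials and simple modules for quiver Hecke superalgebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that quiver Hecke superalgebras give monoidal
categorifications of the quantum cluster algebras $A_q(\fn(w))$, for
every symmetrizable super Cartan datum, every ground field and all
parameters. The ordinary quiver Hecke algebras of non-symmetric type
are included. It follows that the cluster monomials in the dual
canonical basis of a covering quantum group are classes of simple
supermodules. It also follows that quantum Laurent positivity holds
for $A_q(\fn(w))$ and for all acyclic skew-symmetrizable quantum
cluster algebras.
\end{abstract}

\maketitle

\section{Introduction}

Clark and Wang \cite{CW} constructed a canonical basis for quantum
$\mathfrak{osp}(1|2)$ and for a covering algebra with a parameter
$\pi$, $\pi^2=1$. They expected this basis to come from a
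categorification in which $\pi$ is the parity shift. Such a
categorification is now available in rank one \cite{EL,BK}. In higher
rank the half covering quantum group has a canonical basis \cite{CHW},
and it is categorified by quiver Hecke superalgebras
\cite{KKT,HW,KKO}. This raises the question of which dual canonical
basis elements are classes of simple modules. For a symmetric datum
without odd roots, in characteristic zero and with the geometric
parameters, all of them are \cite{VV,Ro}. In general the two bases
differ, even for a symmetric super datum (Example~\ref{ex:sharp}).

We show here that the two bases always agree on cluster monomials.
Fix a symmetrizable super Cartan datum and a Weyl group element $w$,
and let $R$ be the quiver Hecke superalgebra over any field, with any
parameters. We prove that {\em every quantum cluster monomial of
$A_q(\fn(w))$ is the class of a simple $R$-module}, up to a power of
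$q^{1/2}$ (Theorems~\ref{th:main} and \ref{th:quantum}). Thus $R$
yields a monoidal categorification in the sense of Hernandez and
Leclerc \cite{HL}, as formulated in \cite{KKKO2}.

Kang, Kashiwara, Kim and Oh \cite{KKKO2} proved this when the datum is
symmetric without odd roots and the parameters $Q_{ij}(u,v)$ are
polynomials in $u-v$. Their theorem is an input to ours. For
symmetrizable data, Qin \cite{Q2} and McNamara \cite{Mc} showed that
quantum cluster monomials are dual canonical, which in this generality
implies neither simplicity nor positivity. Kashiwara, Kim, Oh and Park
\cite{KKOP} treated the seeds attached to reduced words for ordinary
quiver Hecke algebras of all types. To our knowledge, the statement
for all seeds was open both in non-symmetric type and in the super
case.

As a consequence, the quantum cluster variables of $A_q(\fn(w))$, and
those of any acyclic skew-symmetrizable quantum cluster algebra, have
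positive Laurent expansions in every seed
(Corollary~\ref{cor:pos}). Positivity was proved at $q=1$ in
\cite{GHKK}, and for skew-symmetric quantum cluster algebras in
\cite{Da}.

The method of \cite{KKKO2} rests on $R$-matrices, which come from
deformations of simple modules. For superalgebras these deformations
need not exist (Remark~\ref{rem:noaff}). We get around this by means of
the prime $2$, where the specializations $\pi=1$ and $\pi=-1$ meet
(cf. \cite{EKL}). For one special choice of parameters in
characteristic $2$, we obtain modules and deformations by unfolding to
a symmetric datum. Their $R$-matrices control lattices in
characteristic zero, and this forces the modules to lift to the
superalgebra with generic parameters. All other cases follow by
specialization.

Section~\ref{sec:R} recalls quiver Hecke superalgebras.
Section~\ref{sec:cluster} reduces the simplicity of cluster monomials
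to the existence of modules with prescribed characters. These modules
are constructed in characteristic $2$ in Section~\ref{sec:unfold}, and
are lifted in Section~\ref{sec:lift}. Section~\ref{sec:cover} restores
$q$ and $\pi$ and gives the applications.

\section{Quiver Hecke superalgebras}\label{sec:R}

\subsection{Algebra $R$}

Let $(a_{ij})_{i,j\in I}$ be a generalized Cartan matrix, and let
$d_i$ be positive integers such that $i\cdot j=d_ia_{ij}$ is
symmetric. Let $p:I\to\{0,1\}$ be such that $a_{ij}$ is even whenever
$p(i)=1$. We call this a {\em super Cartan datum}. The choice $p=0$ is
allowed.

{\em Parameters} over a commutative ring $\Bbbk$ are polynomials
$Q_{ii}=0$ and
\[
Q_{ij}(u,v)=Q_{ji}(v,u)=\sum t_{ij}^{ab}u^av^b\qquad(i\ne j).
\]
The sum is over $a,b\in\N$ such that $d_ia+d_jb=-i\cdot j$ and
$p(i)a$, $p(j)b$ are even. The coefficient of $u^{-a_{ij}}$ must be a
unit.

\begin{definition}[\cite{KKT}]
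For $\beta\in\N[I]$ of height $n$, the superalgebra $R(\beta)$ is
generated by $y_1,\dots,y_n$, $\tau_1,\dots,\tau_{n-1}$, and orthogonal
idempotents $e(\nu)$ with sum $1$, indexed by the words $\nu$ of weight
$\beta$. Put $i=\nu_r$, $j=\nu_{r+1}$ and
$\varepsilon=(-1)^{p(i)p(j)}$. Then $y_re(\nu)$ has degree $i\cdot i$
and parity $p(i)$, while $\tau_re(\nu)$ has degree $-i\cdot j$ and
parity $p(i)p(j)$. The relations are:
\begin{enumerate}
\item $y_re(\nu)=e(\nu)y_r$, $\tau_re(\nu)=e(s_r\nu)\tau_r$, and
generators involving disjoint positions supercommute;
\item $(\tau_ry_{r+1}-\varepsilon y_r\tau_r)e(\nu)
=(y_{r+1}\tau_r-\varepsilon\tau_ry_r)e(\nu)=\delta_{ij}e(\nu)$;
\item $\tau_r^2e(\nu)=Q_{ij}(y_r,y_{r+1})e(\nu)$;
\item $(\tau_{r+1}\tau_r\tau_{r+1}-\tau_r\tau_{r+1}\tau_r)e(\nu)$ is
zero unless $\nu_{r+2}=i$. In that case, with
$\Delta=Q_{ij}(y_{r+2},y_{r+1})-Q_{ij}(y_r,y_{r+1})$, it equals
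\[
\frac{\Delta}{y_{r+2}-y_r}e(\nu)\quad\text{or}\quad
(-1)^{p(j)}(y_{r+2}-y_r)\frac{\Delta}{y_{r+2}^2-y_r^2}e(\nu),
\]
according as $p(i)=0$ or $p(i)=1$.
\end{enumerate}
\end{definition}

For $p=0$ this is the ordinary quiver Hecke algebra \cite{KL,Ro}. In
characteristic $2$ it is the ordinary algebra for every $p$, and there
we always forget the parity.

Let $\mathbb S$ be the universal ring of parameters, a localized
polynomial ring over $\Z$, and let $K$ be its fraction field. The usual
monomials $\tau_\sigma y^me(\nu)$ span $R(\beta)$ over any ring. They
are independent over $\mathbb S[1/2]$ by \cite{KKT}. Hence they form a
basis over $\mathbb S$, and so over any ring.

Unless stated otherwise, modules over a field are finite dimensional
and graded by degree and parity. Simple modules are counted up to
shifts. The induction product, denoted by $\circ$, is exact in each
variable.

\subsection{Characters}

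Let $\fn$ be the positive part of the Kac--Moody algebra of $(a_{ij})$
over $\Q$. The graded dual $\A$ of $U(\fn)$ is a commutative domain.
We regard its elements as functions on words. It has derivations
\[
(e_if)(\nu)=f(\nu i),\qquad (e_i^*f)(\nu)=f(i\nu).
\]
The {\em character} of a module is $\ch M:\nu\mapsto\dim e(\nu)M$. The
next proposition is due to \cite{KL} for $p=0$ and to \cite{KKO} in
general (see also \cite{HW}).

\begin{prop}\label{prop:known}
Let $\Bbbk$ be a field.
\begin{enumerate}
\item The characters of the simple modules are distinct and form a
basis $\cS$ of $\A$, and $\ch(M\circ N)=\ch M\ch N$. Simple modules
remain simple on extending the field or forgetting the gradings.
\item Let $\partial=e_i$ or $e_i^*$, let $b\in\cS$, and let $n$ be
maximal with $\partial^nb\ne0$. Then $\partial^nb/n!\in\cS$, and this
element together with $n$ determines $b$.
\item The graded Grothendieck ring, with the parity shift set to $1$,
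is the dual $A_q(\fn)$ of the $\Z[q,q^{-1}]$-form of $U_q(\fn)$.
\end{enumerate}
\end{prop}

By (2), the kernel of any power of $e_i$ or $e_i^*$ is spanned by a
subset of $\cS$. We call $f\in\A$ {\em simple} if $f\in\cS$, and {\em
effective} if it is the character of a module. By (1), for a given
datum these notions depend only on the kernel of $\mathbb S\to\Bbbk$.

\subsection{Specializations}

Every nonzero prime ideal of $\mathbb S$ is the center of a discrete
valuation ring $\cO$ with $\mathbb S\subset\cO\subset K$. A module over
$K$ contains a graded $R$-stable $\cO$-lattice, since $R(\beta)$ has
finite rank in each degree. Reducing this lattice proves the following.

\begin{lemma}\label{lem:spec}
An element of $\A$ which is effective over $K$ is effective over every
field, for all parameters.
\end{lemma}

Order $I$. For $i<j$ define $Q^0_{ij}=1$ if $a_{ij}=0$, and otherwise
\begin{equation}\label{eq:Q0}
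Q^0_{ij}(u,v)=\big(u^{-a_{ij}/g_{ij}}-v^{-a_{ji}/g_{ij}}\big)^{g_{ij}},
\qquad g_{ij}=\gcd(a_{ij},a_{ji}).
\end{equation}
These are parameters over $\Z$ for $p=0$. Modulo $2$ they are
parameters for every $p$. Indeed, if $a_{ij}$ is even, then either
$a_{ij}/g_{ij}$ is even or $Q^0_{ij}$ is a square, and in both cases
only even powers of $u$ survive. The same applies to $v$.

From now on $\cO\subset K$ is a discrete valuation ring centered at the
resulting point $\mathbb S\to\mathbb F_2$, and $k$ is an algebraic
closure of its residue field. Over $k$ we always use the parameters
$Q^0$.

\section{Cluster monomials}\label{sec:cluster}

\subsection{Algebra $\A_w$}

For a dominant weight $\lambda$, we embed the simple module
$V(\lambda)$ in $\A$ by
$v\mapsto(\nu\mapsto\langle v_\lambda^*,e_{\nu_1}\cdots e_{\nu_n}v\rangle)$.
This embedding commutes with the $e_i$, and its image is
\begin{equation}\label{eq:V}
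V(\lambda)=\{f\in\A\mid (e_j^*)^{\langle h_j,\lambda\rangle+1}f=0
\text{ for all }j\}.
\end{equation}
Extremal vectors $v_{w\lambda}$ are normalized by divided powers.

Fix a reduced word $\bi=(i_1,\dots,i_\ell)$ for $w$. Set
$w_r=s_{i_1}\cdots s_{i_r}$ and $x_r=v_{w_r\varpi_{i_r}}\in\A$. Let
$r^+$ be the next position with letter $i_r$. If there is none, put
$r^+=\infty$ and call $r$ {\em frozen}. The other positions are {\em
mutable}. For mutable $s$ set
\begin{equation}\label{eq:B}
b_{rs}=\begin{cases}
1,& s=r^+,\\
-1,& r=s^+,\\
a_{i_ri_s},& r<s<r^+<s^+,\\
-a_{i_ri_s},& s<r<s^+<r^+,\\
0,&\text{otherwise.}
\end{cases}
\end{equation}

The $e_i$ define an action of $\fn$ on $\A$ by derivations. Let $\A_w$
be the algebra of invariants of $\fn\cap w\fn$. Since $\A$ is a domain,
\begin{equation}\label{eq:closed}
f\in\A,\quad 0\ne g\in\A_w,\quad fg\in\A_w\quad\Longrightarrow\quad f\in\A_w.
\end{equation}
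We use the following facts from \cite{GLS2,GY}.
\begin{enumerate}
\item $\A_w$ is the cluster algebra with initial seed
$((x_r),(b_{rs}))$, where frozen variables are not inverted. In
particular, its elements are Laurent polynomials in every seed. The
cluster variables are weight vectors.
\item $\A_w$ is a polynomial ring on minors $D_1,\dots,D_\ell$ of
weights $w_{r-1}\alpha_{i_r}$, and $D_r$ is obtained from $x_r$ by
applying divided powers of the $e_j^*$.
\item After adjoining $q^{1/2}$, the quantum analogue
$A_q(\fn(w))\subset A_q(\fn)$ is a quantum cluster algebra \cite{BZ}
with the same exchange matrix. Its initial variables are the quantum
minors lifting the $x_r$, up to powers of $q^{1/2}$.
\end{enumerate}

For an arbitrary seed $t$ we again denote the variables by $x_r$, and
the columns of the exchange matrix by $b_s$. The {\em monomials of $t$}
are the $x^m$ with $m\in\N^\ell$. The seed $\mu_st$ has the new
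variable $x_s'$, where
\begin{equation}\label{eq:exch}
x_sx_s'=x^{[b_s]_+}+x^{[-b_s]_+}.
\end{equation}
A {\em cluster monomial} is a monomial of some seed.

\subsection{The initial seed}

In the rest of this section the field and the parameters are arbitrary.
The next lemma is a general property of perfect bases (cf. \cite{BKK}).

\begin{lemma}\label{lem:initial}
The monomials of the initial seed are simple.
\end{lemma}

\begin{proof}
We use induction on $\ell$. Let $i=i_1$ and
$\lambda=\sum m_r\varpi_{i_r}$. The integers
$n_r=-\langle h_i,w_r\varpi_{i_r}\rangle$ are nonnegative, and we put
$n=\sum m_rn_r$. By the Leibniz rule, $x^m$ lies in $V(\lambda)$ and is
killed by $e_i^{n+1}$. Moreover $e_i^nx^m/n!$ is an initial monomial
for $(i_2,\dots,i_\ell)$, so it is simple.

By \eqref{eq:V}, every $b\in\cS$ occurring in $x^m$ lies in
$V(\lambda)\cap\ker e_i^{n+1}$. It has $h_i$-weight $-n$ in the
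integrable module $V(\lambda)$, so $e_i^nb\neq0$. By
Proposition~\ref{prop:known}(2), the $e_i^nb/n!$ are distinct elements
of $\cS$. Hence only one $b$ occurs, with coefficient $1$.
\end{proof}

\subsection{Mutation}

A monomial of $\mu_st$ containing $x_s'$ to the power $n$ has the form
$x^h(1+x^{b_s})^n$, with $h_s=-n$.

\begin{lemma}\label{lem:segment}
Let $x^h(1+x^{b_s})^n$ be a monomial of $\mu_st$. Suppose that all
exponents of $f\in\A_w$ in the seed $t$ lie on the segment from $h$ to
$h+nb_s$. Then $f$ is a scalar multiple of this monomial.
\end{lemma}

\begin{proof}
We have $f=x_s^{-n}P$, with $P$ a Laurent polynomial in the other
variables. Since $f$ is Laurent in $\mu_st$, the $n$th power of the
right side of \eqref{eq:exch} divides $P$. Hence the given monomial
divides $f$ in the Laurent ring of $t$. By comparing Newton polytopes
we see that the quotient is constant.
\end{proof}

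\begin{lemma}\label{lem:propagate}
Suppose that the monomials of a seed $t$ are simple.
\begin{enumerate}
\item Let $\ch M\in\A_w$, and let $L$ be a composition factor of $M$.
Then $\ch L\in\A_w$, and its Laurent expansion in $t$ has coefficients
in $\N$.
\item If $x_s'$ is effective, then the monomials of $\mu_st$ are
simple.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Choose $a\in\N^\ell$ such that $x^a\ch M$ is a polynomial in the
$x_r$, and let $N$ be simple with character $x^a$. The characters of
the composition factors of $M\circ N$ are then monomials of $t$. The
same holds for its subquotient $L\circ N$. Now use \eqref{eq:closed}.

(2) A monomial $f=x^h(1+x^{b_s})^n$ of $\mu_st$ is effective, say
$f=\sum_j\ch L_j$ with $L_j$ simple. By (1) and
Lemma~\ref{lem:segment}, $\ch L_j=c_jf$. The coefficient of $x^h$ shows
that the $c_j$ are positive integers with sum $1$.
\end{proof}

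\begin{cor}\label{cor:span}
The set $\cS\cap\A_w$ is a basis of $\A_w$. If all cluster variables
are effective, then all cluster monomials are simple.
\end{cor}

\begin{proof}
Each $e_j^*$ is induced by a restriction functor. So every monomial in
the $D_r$ has an effective positive multiple, and
Lemma~\ref{lem:propagate}(1) applies to it. The second claim follows
from Lemmas~\ref{lem:initial} and \ref{lem:propagate}(2).
\end{proof}

\section{Unfolding}\label{sec:unfold}

\subsection{The symmetric datum}

Let $d$ be the least common multiple of the $d_i$, and put $n_i=d/d_i$.
Define a graph with vertex set
\[
\tilde I=\{(i,c)\mid i\in I,\ c\in\Z/n_i\}.
\]
If $a_{ij}<0$ and $c\equiv c'$ modulo $\gcd(n_i,n_j)$, we join $(i,c)$
and $(j,c')$ by $g_{ij}$ edges. There are no other edges. The Cartan
matrix of this graph satisfies
\begin{equation}\label{eq:fold}
\sum_{c}\tilde a_{(i,c),(j,c')}=a_{ij}.
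\end{equation}
Objects attached to this symmetric datum carry a tilde.

The Chinese remainder theorem and expansion into digits identify the
set $\Z/n$ with $\prod_l(\Z/l)^{v_l(n)}$, where $l$ runs over the
primes. Reduction modulo a divisor of $n$ becomes a coordinate
projection. Hence
\[
\Gamma=\prod_l(\Z/l)^{v_l(d)}
\]
acts on the graph by digitwise addition, and its orbits are the fibers
of $\tilde I\to I$. We use this group instead of $\Z/d$ because {\em
every subgroup of $\Gamma$ has a complement}.

Sending each Chevalley generator to the sum of those in its fiber gives
a homomorphism of derived Kac--Moody algebras. It induces an algebra
homomorphism
\[
\res:\tilde\A\to\A,\qquad
(\res f)(\nu)=\sum_{\tilde\nu\mapsto\nu}f(\tilde\nu).
\]
Replacing each letter of $\bi$ by a list of its fiber gives a reduced
word, for an element $\tilde w$. The group $\Gamma$ permutes the
positions $\tilde r$ over each position $r$ of $\bi$ transitively.

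\subsection{Seeds}

A highest weight vector of weight $\tilde\varpi_{(i,c)}$ generates a
copy of $V(\varpi_i)$, on which $s_j$ acts as $\prod_{c'}s_{(j,c')}$.
Together with \eqref{eq:B} and \eqref{eq:fold}, this shows that the
initial seeds satisfy
\begin{equation}\label{eq:seeds}
\res\tilde x_{\tilde r}=x_r,\qquad
\sum_{\tilde r\mapsto r}\tilde b_{\tilde r\tilde s}=b_{rs}.
\end{equation}
Folding theorems of the following kind are due to Demonet \cite{De}. We
give a proof in our setting, adapting the argument of \cite{GLS1} which
excludes loops and $2$-cycles.

\begin{prop}\label{prop:fold}
Every cluster variable of $\A_w$ is the image under $\res$ of a cluster
variable of $\tilde\A_{\tilde w}$.
\end{prop}

\begin{proof}
Let $\Pi$ be the preprojective algebra of $\tilde I$ over $\C$. We
orient the edges by the order on $I$, so that $\Gamma$ acts on $\Pi$.
We recall some results of \cite{BIRS} (see also \cite{GLS2}). The
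submodules of free modules over a finite-dimensional quotient
$\Pi_{\tilde w}$ form a stably $2$-Calabi--Yau Frobenius category. Our
reduced word gives a cluster tilting object $T=\bigoplus T_{\tilde r}$,
whose frozen summands are the indecomposable projective
$\Pi_{\tilde w}$-modules. Apart from arrows between frozen vertices,
the quiver of $\End T$ is that of the initial seed. This remains true
under mutation.

The initial object satisfies
${}^\gamma T_{\tilde r}\cong T_{\gamma\tilde r}$ for
$\gamma\in\Gamma$. Let $T$ be any iterated mutation with this property.
We claim that, for mutable $\tilde s$ and $\gamma\in\Gamma$, its quiver
has
\begin{enumerate}
\item[(a)] no arrow $\tilde s\to\gamma\tilde s$;
\item[(b)] no path $\tilde s\to\tilde r\to\gamma\tilde s$.
\end{enumerate}

Let $S_{\tilde r}$ be the simple $\End T$-modules. For mutable
$\tilde r$, the two exchange sequences give a projective resolution of
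$S_{\tilde r}$ of length $3$. It shows that
\begin{equation}\label{eq:CY}
\dim\Ext^2(S_{\tilde r},S_{\tilde r'})=\dim\Ext^1(S_{\tilde r'},S_{\tilde r}).
\end{equation}
For frozen $\tilde r$, a minimal right $\operatorname{add}T$-approximation
gives an exact sequence
$0\to T''\to T'\to\operatorname{rad}T_{\tilde r}\to0$ with
$T',T''\in\operatorname{add}T$. This yields a resolution of length at
most $2$. By minimality $T''$ has no projective-injective summand, so
$\Ext^2$ vanishes between frozen simple modules. In particular,
$\End T$ has finite global dimension.

Without changing $\gamma\tilde s$, we may take $\gamma$ in a complement
to the stabilizer of $\tilde s$. Put $C=\langle\gamma\rangle$ and
$E=\End(\bigoplus_{c\in C}{}^cT)\rtimes C$. Then $E$ has finite global
dimension, and $S=\Ind S_{\tilde s}=\Ind S_{\gamma\tilde s}$ is a simple
$E$-module. By Lenzing's theorem \cite{Le}, every trace on the basic
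algebra of $E$ vanishes on its radical.

An arrow as in (a) gives a loop at $S$. The coefficient of this loop is
a trace, which is impossible. So (a) holds. By \eqref{eq:CY} and the
frozen case, $\Ext^2(S_{\tilde r},S_{\gamma'\tilde r})=0$ for all
$\tilde r$ and all $\gamma'\in\Gamma$. Thus $\Ext_E^2(S',S')=0$ for
every simple $E$-module $S'$. It follows that no relation of the basic
algebra involves a cycle of length $2$. A path as in (b) gives arrows
$\alpha,\alpha'$ in opposite directions between $S$ and a simple
summand of $\Ind S_{\tilde r}$. The sum of the coefficients of
$\alpha\alpha'$ and $\alpha'\alpha$ is then a trace, which is again
impossible. This proves the claim.

By (a), the mutations at the positions over $s$ commute, so their
product preserves the $\Gamma$-symmetry of $T$. By (b), for fixed $r$
and $\tilde s$, the entries $\tilde b_{\tilde r\tilde s}$ are all
nonnegative or all nonpositive. If \eqref{eq:seeds} holds, we therefore
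have
\[
\sum_{\tilde r\mapsto r}[\pm\tilde b_{\tilde r\tilde s}]_+=[\pm b_{rs}]_+.
\]
The mutation formulas now show that \eqref{eq:seeds} is preserved on
mutating at $s$ and at all positions over $s$. The proposition follows
by induction.
\end{proof}

\subsection{Deformations}

The following is a weak form of the affinizations of \cite{KP}.

\begin{definition}
A {\em deformation} of a module $M$ over $k$ is an $R(\beta)[z]$-module
$\hat M$, free of finite rank over $k[z]$, such that
$\hat M/z\hat M\cong M$ and every $y_r$ is invertible on
$\hat M[z^{-1}]$.
\end{definition}

\begin{prop}\label{prop:two}
Over $k$, all cluster monomials are simple, and the simple module of
each cluster variable has a deformation.
\end{prop}

\begin{proof}
Let $x=\res\tilde x$ be a cluster variable. Let $F=\Q_2(\omega)$, with
$\omega$ a primitive $d$th root of unity. Consider the ordinary quiver
Hecke algebra $\tilde R$ over $F$ whose parameters are $(U-V)^{g_{ij}}$
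for joined vertices $(i,c),(j,c')$ with $i<j$, and $1$ for distinct
vertices which are not joined. By the main theorem of \cite{KKKO2},
$\tilde x$ is the character of an $\tilde R$-module $W$.

We make $W$ an ungraded module over the ordinary algebra $R_F$ with
parameters $Q^0$. This is an instance of Webster's unfurling \cite{We}.
The completion of $\tilde R$ acts faithfully on
$\bigoplus_{\tilde\nu}F[[\tilde y_1,\dots,\tilde y_n]]e(\tilde\nu)$. The
substitutions
\[
e(\nu)=\sum_{\tilde\nu\mapsto\nu}e(\tilde\nu),\qquad
y_re(\tilde\nu)=\omega^{d_ic}\exp(d_i\tilde y_r)e(\tilde\nu)
\quad\text{for }\tilde\nu_r=(i,c)
\]
identify this space with a completion of the polynomial representation
of $R_F$. There $\tau_re(\nu)$ acts as
\[
(y_r-y_{r+1})^{-1}(s_r-1),\qquad s_r,\qquad\text{or}\quad
s_rQ^0_{\nu_r\nu_{r+1}}(y_r,y_{r+1}),
\]
according as $\nu_r$ is equal to, greater than or less than
$\nu_{r+1}$. The $\tilde\tau_r$ act by the analogous formulas.

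For $i<j$, the series
$Q^0_{ij}(\omega^{d_ic}e^{d_iU},\omega^{d_jc'}e^{d_jV})$ is a unit times
the parameter of $\tilde R$ at $(i,c),(j,c')$. The series
$\omega^{d_ic}e^{d_iU}-\omega^{d_ic'}e^{d_iV}$ is a unit if $c\ne c'$,
and a unit times $U-V$ if $c=c'$. So every generator of $R_F$ acts by
an element of the completion of $\tilde R$. Thus $R_F$ acts on $W$. The
character is $x$, and the eigenvalues of the $y_r$ are roots of unity.

By the basis theorem, $W$ has a stable lattice over the valuation ring
of $F$. Reducing it and extending scalars, we get an ungraded module
$\overline W$ over $k$, with character $x$, on which the $y_r$ are
invertible.

Let an element $h\in R$ of degree $m$ act on
$\overline W\otimes k[z,z^{-1}]$ as $h\otimes z^m$. Let $\hat M$ be the
$R[z]$-submodule generated by $\overline W\otimes1$. It is graded. It is
also a $k[z]$-lattice, because the degrees in $R(\beta)$ are bounded
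below. Hence $M=\hat M/z\hat M$ is a graded module with character $x$,
and $\hat M$ is a deformation of it. Now apply
Corollary~\ref{cor:span}.
\end{proof}

\begin{remark}\label{rem:noaff}
Such deformations need not exist in other characteristics. For
$\mathfrak{osp}(1|4)$, with $i$ odd and $j$ even, one frozen variable of
$\A_{w_0}$ is supported on the word $iji$. On any module with this
support, the braid relation gives $y_1=y_3$. Since $y_1$ and $y_3$
anticommute, $2y_1^2=0$.
\end{remark}

\section{$R$-matrices and lifting}\label{sec:lift}

\subsection{$R$-matrices}

In this subsection and the next we work over $k$ and ignore gradings.
The $y_r$ still act nilpotently on all finite-dimensional modules
considered.

Let $\hat M$ be a deformation of $M$. The intertwiners of
\cite[\S1.3]{KKK} give maps
\[
\mathsf R_X:X\circ\hat M\longrightarrow\hat M\circ X,
\]
natural in $X$, with
$\mathsf R_{X\circ Y}=(\mathsf R_X\circ Y)(X\circ\mathsf R_Y)$. They are
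multiplicative in $\hat M$ in the same way, for products taken over
$k[z]$. The composite of $\mathsf R_X$ with the reverse intertwiner is
induced by $\prod Q_{\nu_a\nu_b}(y_a,y_b)$, where $a$ is a position of
$X$, $b$ is a position of $\hat M$, and $\nu_a\ne\nu_b$. Since $y_a$ is
nilpotent and $y_b$ becomes invertible, $\mathsf R_X$ is invertible
over $k[z,z^{-1}]$.

For $X\ne0$, let $\kappa(X)$ be the least integer such that
$z^{\kappa(X)}\mathsf R_X$ is regular at $z=0$. Let
\[
\mathsf r_X:X\circ M\to M\circ X
\]
be its value there, which is nonzero. Set $\kappa(0)=-\infty$. By
naturality, $\kappa$ does not increase on passing to a subquotient. If
$X\circ M$ is simple, then $\mathsf r_X$ is invertible.

We need \cite[Lemma 3.1]{KKKO1}, which reads as follows. If
$Z\subset M_1\circ M_2$ and $Y\subset M_2\circ M_3$ are submodules with
$Z\circ M_3\subset M_1\circ Y$, then some submodule $N\subset M_2$
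satisfies
\begin{equation}\label{eq:rigid}
Z\subset M_1\circ N,\qquad N\circ M_3\subset Y.
\end{equation}
The mirror statement also holds. The next lemma extends an argument of
\cite{KKKO1,KKKO2} from simple modules to the non-simple ones which
arise from lattices.

\begin{lemma}\label{lem:key}
Suppose that $M\circ M$ is simple. Let $f:X\circ M\to S$ be a surjection
onto a simple module, such that $f(N\circ M)\ne0$ for every nonzero
submodule $N\subset X$. Then $\kappa(\ker f)<\kappa(S)$.
\end{lemma}

\begin{proof}
Put $Y=\ker f$ and $n=\kappa(X)+\kappa(M)$. The map $\mathsf r_M$ is a
nonzero scalar. So $z^n\mathsf R_{X\circ M}$ is regular, and its value
$\rho$ at $z=0$ is a nonzero multiple of $\mathsf r_X\circ M$.

Let $Z\subset X\circ M$ be a submodule with
$\rho(Z\circ M)\subset M\circ Y$. By \eqref{eq:rigid}, there is
$N\subset X$ with $\mathsf r_X(Z)\subset M\circ N$ and
$N\circ M\subset Y$. The hypothesis gives $N=0$, so
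$\mathsf r_X(Z)=0$.

By naturality this applies to $Z=Y$. Hence $\rho$ vanishes on
$Y\circ M$, and $\kappa(Y)<n$. It cannot apply to $Z=X\circ M$, as
$\mathsf r_X\neq0$. Hence $\rho$ induces a nonzero map
$S\circ M\to M\circ S$, and $\kappa(S)=n$.
\end{proof}

The mirror argument proves the same statement for maps $M\circ X\to S$,
with $\kappa$ replaced by the function $\kappa'$ defined from
$\mathsf R_X^{-1}$. If $\mathsf r_X$ is invertible, then
$\kappa'(X)=-\kappa(X)$.

\subsection{Linear forms attached to a seed}

Fix a seed $t$. By Proposition~\ref{prop:two}, there are simple modules
$M_r$ with characters $x_r$, and they have deformations $\hat M_r$. For
$m\in\N^\ell$ the module
$M^m=M_1^{\circ m_1}\circ\cdots\circ M_\ell^{\circ m_\ell}$ is simple.

Let $\kappa_r$ be the function attached to $\hat M_r$. The maps
$\mathsf r_{M_s}$ are invertible, so $m\mapsto\kappa_r(M^m)$ is
additive. We extend it to a linear form $\kappa_r$ on $\Q^\ell$. For
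the same reason, the product deformation of $M^a$ gives the linear form
$\kappa_a=\sum a_r\kappa_r$.

\begin{lemma}\label{lem:forms}
Let $s$ be mutable.
\begin{enumerate}
\item We have $\kappa_r(b_s)\ne0$ if and only if $r=s$.
\item If $x^m$ has weight zero and $\kappa_r(m)=0$ for all $r\neq s$,
then $m\in\Q b_s$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $M_s'$ have character $x_s'$. The module $X=M_s'\circ M_s$ has
the two composition factors $M^{[\pm b_s]_+}$. For $r\ne s$, both
$M_s'\circ M_r$ and $M_s\circ M_r$ are simple. So the map $\mathsf r_X$
attached to $\hat M_r$ is invertible, and it induces invertible maps on
both composition factors. Hence $\kappa_r$ takes the same value on
them. For $r=s$ the two values differ, by Lemma~\ref{lem:key} applied
to a simple quotient of $M_s'\circ M_s$.

(2) The weights of $\A_w$ span a space whose dimension is the number of
distinct letters of $\bi$, that is, the number of frozen positions. So
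the exponents of weight zero span a space whose dimension is the number
of mutable positions. The columns of the exchange matrix lie in this
space and are independent by (1). They are therefore a basis of it, and
(2) follows from (1).
\end{proof}

\subsection{Lifting to characteristic zero}

The proof below traps a character between its highest and lowest
monomials, in the spirit of the degrees and codegrees of \cite{KK,Q1}.

\begin{prop}\label{prop:lift}
If the monomials of $t$ are simple over $K$, then $x_s'$ is simple over
$K$ for every mutable $s$.
\end{prop}

\begin{proof}
Let $M_K^m$ be the simple module over $K$ with character $x^m$. By
Corollary~\ref{cor:span},
\begin{equation}\label{eq:expand}
x^h+x^{h+b_s}=x_s'=\sum_{L\in\mathcal L}c_L\ch L,\qquad c_L\neq0,
\end{equation}
for a finite set $\mathcal L$ of simple modules over $K$. Their
characters lie in $\A_w$ and have the same weight.

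Let $a\in\Z_{>0}^\ell$. After replacing $a$ by a multiple, every
$x^a\ch L$ is a polynomial in the $x_r$. So each $L\circ M_K^a$ has a
simple quotient of the form $M_K^{g(L)+a}$, with $g(L)\in\Z^\ell$. We
claim that:
\begin{enumerate}
\item[(i)] the exponents $g(L)$ are distinct;
\item[(ii)] $x^{g(L)}$ has coefficient $1$ in $\ch L$, and every other
exponent $m$ of $\ch L$ satisfies $\kappa_a(m)<\kappa_a(g(L))$.
\end{enumerate}

Fix one of these exponents $g$, and let $X$ be the direct sum of the
$L\in\mathcal L$ with $g(L)=g$. After shifting the degrees and parities
of the summands, the quotient maps add up to a homomorphism
\[
f:X\circ M_K^a\longrightarrow M_K^{g+a}.
\]
Consider the linear map
\[
\phi:X\to\Hom_K(M_K^a,M_K^{g+a}),\qquad u\mapsto f(u\otimes-).
\]
Its kernel is a submodule containing none of the summands of $X$. These
summands are simple and pairwise non-isomorphic, so $\phi$ is
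injective.

Choose graded $R$-stable $\cO$-lattices $\mathbf M\subset M_K^a$ and
$\mathbf S\subset M_K^{g+a}$. Then
\[
\mathbf X=\phi^{-1}\big(\Hom_\cO(\mathbf M,\mathbf S)\big)
\]
is a graded $R$-stable lattice in $X$. Its image under $\phi$ is
saturated, so $\phi$ remains injective on
$\overline X=k\otimes_\cO\mathbf X$. The reductions of $\mathbf M$ and
$\mathbf S$ have characters $x^a$ and $x^{g+a}$. By
Proposition~\ref{prop:two}, they are the simple modules $M^a$ and
$M^{g+a}$. Thus the reduction
\[
\bar f:\overline X\circ M^a\longrightarrow M^{g+a}
\]
satisfies the hypothesis of Lemma~\ref{lem:key}.

The composition factors of $\ker\bar f$ have the form $M^{m+a}$, and
the lemma gives $\kappa_a(m)<\kappa_a(g)$ for each of them. So $x^g$
has coefficient $1$ in $\ch X$, and all other exponents have smaller
$\kappa_a$. Each summand of $X$ has nonnegative Laurent coefficients
and contributes to $x^g$. Hence there is only one summand, which proves
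(i) and (ii).

Now take $L\in\mathcal L$ with $\kappa_a(g(L))$ maximal. By (i) and
(ii), $x^{g(L)}$ occurs in no other term of the sum in
\eqref{eq:expand}. So $g(L)$ is $h$ or $h+b_s$. This gives the upper
bound in
\begin{equation}\label{eq:strip}
\min\{0,\kappa_a(b_s)\}\le\kappa_a(m-h)\le\max\{0,\kappa_a(b_s)\},
\end{equation}
for every exponent $m$ of every $\ch L$ with $L\in\mathcal L$. The
mirror argument, using quotients of $M_K^a\circ L$ and the form
$-\kappa_a$, gives the lower bound.

The inequalities \eqref{eq:strip} are homogeneous in $a$ and hold for
all positive $a$. By continuity they hold when $a$ is a coordinate
vector. By Lemma~\ref{lem:forms}, $m$ then lies on the segment from $h$
to $h+b_s$. By Lemma~\ref{lem:segment}, $\ch L$ is a multiple of
$x_s'$. The multiple is $1$ by (ii).
\end{proof}

\begin{theorem}\label{th:main}
For every super Cartan datum, every field, all parameters and every
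$w$, each cluster monomial of $\A_w$ is the character of a simple
$R$-module.
\end{theorem}

\begin{proof}
Over $K$ this follows by induction along mutations, using
Lemma~\ref{lem:initial}, Proposition~\ref{prop:lift} and
Lemma~\ref{lem:propagate}(2). By Lemma~\ref{lem:spec}, all cluster
variables are then effective over every field and for all parameters.
Corollary~\ref{cor:span} completes the proof.
\end{proof}

\section{The quantum and covering algebras}\label{sec:cover}

\subsection{Monoidal categorification}

Let $\mathcal C_w$ be the category of modules with character in $\A_w$.
It is closed under $\circ$ and extensions, and also under subquotients
by Lemma~\ref{lem:propagate}(1). We write $[M]\in A_q(\fn)$ for the
graded class of $M$.

\begin{theorem}\label{th:quantum}
Keep the setting of Theorem~\ref{th:main}.
\begin{enumerate}
\item Every quantum cluster monomial of $A_q(\fn(w))$ is the class of a
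simple object of $\mathcal C_w$, up to a power of $q^{1/2}$.
\item The classes of the simple objects of $\mathcal C_w$ form a basis
of $A_q(\fn(w))$ over $\Q(q^{1/2})$. The structure constants of this
basis, and the Laurent coefficients of its elements in every seed, lie
in $\N[q^{\pm1/2}]$.
\end{enumerate}
\end{theorem}

\begin{proof}
(1) By Theorem~\ref{th:main}, it suffices to show that the simple
module of each cluster variable has the corresponding quantum cluster
variable as its class, up to a power of $q^{1/2}$.

For an initial variable, the quantum version of \eqref{eq:V} places the
class in a one-dimensional extremal weight space. So it is proportional
to the quantum minor. Both elements belong to $\Z[q,q^{-1}]$-bases of
$A_q(\fn)$, and they agree at $q=1$. Their ratio is therefore a power of
$q$.

Assume the claim for the variables $X_r$ of a quantum seed, and put
$P_\pm=X^{[\pm b_s]_+}$. Let $M_s'$ have character $x_s'$. By
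\eqref{eq:exch} and the quantum exchange relation, both $X_s[M_s']$ and
$X_sX_s'$ have the form $q^\alpha P_++q^{\alpha'}P_-$. So, for a
suitable $n\in\frac12\Z$, the element $Y=[M_s']-q^nX_s'$ satisfies
$X_sY=cP_-$ with $c$ a scalar.

Suppose that $Y\neq0$. Divide it by the largest possible power of
$q^{1/2}-1$, and set $q^{1/2}=1$. We find that $x_s^{-1}x^{[-b_s]_+}$
lies in $\A$, hence in $\A_w$ by \eqref{eq:closed}. This contradicts
Lemma~\ref{lem:segment}. So $Y=0$.

(2) By (1), $A_q(\fn(w))$ lies in the span of these classes. By
Corollary~\ref{cor:span}, the dimensions agree in each weight. The
structure constants are graded composition multiplicities. So are the
coefficients of the polynomial $[L]X^a$, for $a$ large, up to powers of
$q^{1/2}$.
\end{proof}

\subsection{Positivity}

Formula \eqref{eq:B} makes sense for any word $\bi$, reduced or not.
Let $B_\bi$ be its square submatrix on the mutable positions.

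\begin{cor}\label{cor:pos}
Suppose that a quantum cluster algebra has a seed with principal part
$B_\bi$, for some word $\bi$ and some symmetrizable Cartan matrix. Then
the Laurent coefficients of every quantum cluster variable in every
seed lie in $\N[q^{\pm1/2}]$. In particular, this holds for all acyclic
skew-symmetrizable quantum cluster algebras.
\end{cor}

\begin{proof}
Adjoin a vertex $*$ to $I$, with $d_*=1$ and $i\cdot *=-2d$ for all
$i\in I$. The word $(i_1,*,i_2,*,\dots,i_\ell)$ admits no braid move or
cancellation, so it is reduced. Its matrix contains $B_\bi$ as a
principal submatrix. We freeze the new positions and apply
Theorem~\ref{th:quantum} with $p=0$. This proves positivity for one
quantum cluster algebra with principal part $B_\bi$.

Quantum exchange matrices have full rank. So, by Tran's separation
formula \cite{Tr}, the Laurent coefficients are those of the quantum
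$F$-polynomials, up to powers of $q^{1/2}$. These polynomials depend
only on the principal part, its symmetrizer and the mutation sequence.
On each connected component the symmetrizer is unique up to a scalar,
which only replaces $q$ by a power of $q$. This proves the first
assertion.

For $\bi=(1,\dots,n,1,\dots,n)$, the entry $b_{rs}$ of $B_\bi$ is
$a_{rs}$ if $r<s$ and $-a_{rs}$ if $r>s$. After renumbering, every
acyclic skew-symmetrizable matrix has this form.
\end{proof}

\subsection{Canonical basis for the covering algebra}

Assume now that the datum is {\em bar-consistent}, that is,
$d_i\equiv p(i)\pmod2$. The half covering quantum group is generated by
elements $\theta_i$. Its integral form over $\Z[q^{\pm1},\pi]/(\pi^2-1)$
has a canonical basis, defined up to factors of $\pi$, which
specializes to the usual one at $\pi=1$ \cite{CHW}. For $b$ in this
basis, let $b^*(\nu)$ be the coefficient of $b$ in
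$\theta_\nu=\theta_{\nu_1}\cdots\theta_{\nu_n}$. The functions $b^*$
form the {\em dual canonical basis}. We compare them with
\[
\ch_{q,\pi}L:\nu\mapsto\sum_{n,\epsilon}
\dim\big(e(\nu)L\big)_{n,\epsilon}\,q^n\pi^\epsilon .
\]

\begin{cor}\label{cor:cover}
Let the field have characteristic different from $2$, and let $L$ be
the simple supermodule of a cluster monomial. After a shift of degree
and parity, $\ch_{q,\pi}L$ belongs to the dual canonical basis of the
covering quantum group.
\end{cor}

\begin{proof}
Quantum cluster monomials are dual canonical up to powers of $q^{1/2}$
\cite{Q2,Mc}. By Theorem~\ref{th:quantum}, we may thus assume that
$\ch_{q,\pi}L$ agrees at $\pi=1$ with some $b^*$.

Let $\mathbf t^2=-1$. The twistor of \cite{CFLW} sends
$q\mapsto\mathbf t^{-1}q$, $\pi\mapsto-\pi$ and
$\theta_\nu\mapsto\mathbf t^{c(\nu)}\theta_\nu$, and it multiplies each
canonical basis element by a power of $\mathbf t$. Here exchanging
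adjacent letters $i\ne j$ changes $c(\nu)$ by the even number
$i\cdot j+2p(i)p(j)$, modulo $4$. It follows that
$n+2\epsilon+c(\nu)$ is constant modulo $4$ on all terms
$q^n\pi^\epsilon$ of all the $b^*(\nu)$.

By bar-consistency, the generators of $R$ preserve the same quantity.
So it is also constant on the simple supermodule $L$. A function with
this property is determined up to a factor of $\pi$ by its value at
$\pi=1$.
\end{proof}

Corollary~\ref{cor:cover} cannot be extended to all simple
supermodules, even for a symmetric datum in characteristic zero. The
following is a super version of an example of Kashiwara \cite{Ka}.

\begin{example}\label{ex:sharp}
Let $I=\{i,j\}$, with both vertices odd, $d_i=d_j=1$ and
$a_{ij}=a_{ji}=-2$. The parity condition forces $Q_{ij}=tu^2+t'v^2$.
The $y_r^2$ vanish on the two-dimensional simple modules of $R(2i)$ and
$R(2j)$. So their outer tensor product becomes a simple
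$R(2i+2j)$-module on setting $\tau_2=0$. It is supported on the word
$iijj$.

No dual canonical basis element has this support. At $q=\pi=1$, such an
element would be a simple character of the ordinary algebra over $\Q$
with $Q_{ij}=(u-v)^2$, by \cite{VV,Ro}. The module would again be an
outer tensor product of two-dimensional modules, with $\tau_2=0$. But
on that tensor product $(y_2-y_3)^2=-2y_2y_3\neq0$.
\end{example}

\end{document}
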